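\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{A Non-Ergodic Planar Particle System\\ with a Unique Stationary Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liggett asked whether an interacting particle system with a single stationary measure must converge to it from every initial configuration. For finite-range systems on $\Z$ the answer is yes, by a theorem of Mountford. We show that it is no on $\Z^d$ for every $d\geq 2$. Our example has finitely many states and translation-invariant rates of finite range, and its stationary measure is unique among all probability measures. Earlier examples have infinite range, and their stationary measure is proved unique only among translation-invariant measures. The example has no non-trivial periodic orbit: convergence fails because particles reach the origin at a sparse sequence of deterministic times.
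\end{abstract}

\section{Introduction}

An interacting particle system is the continuous-time relative of a cellular automaton: a local rule is applied at the rings of independent Poisson clocks. It is called ergodic when its law converges to one and the same measure from every initial configuration. An ergodic system has a unique stationary measure. In the other direction, uniqueness only gives convergence in Ces\`aro mean. Whether it implies ergodicity is Problem~4 of Chapter~I in Liggett's book~\cite{Lig85}, singled out again in~\cite{Lig12}.

In discrete time the implication fails already on $\Z$. Chassaing and Mairesse~\cite{CM11} showed this for probabilistic cellular automata, and T\"orm\"a~\cite{Tor15} for deterministic ones. Both examples depend on synchronous updates. In continuous time, Mountford~\cite{Mou95} and Ram\'irez and Varadhan~\cite{RV96} proved that every limit point of a finite-range system on $\Z$ is stationary, so that the implication holds there.

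The known approach to a counterexample is the rotation mechanism proposed by Maes and Shlosman~\cite{MS11}. Jahnel and K\"ulske~\cite{JK14} used it in dimension $d\geq3$ to obtain systems with a periodic orbit and a unique \emph{translation-invariant} stationary measure. K\"oppl and Jahnel~\cite{KJ24} extended this to $d=1,2$ with long-range interactions. All these systems have infinite range. To our knowledge, the problem was open for finite-range systems in every dimension $d\geq 2$.

We settle it in all these dimensions (Theorem~\ref{thm:main}). Our example resembles a construction of Boyer, Delacourt, Poupet, Sablik and Theyssier~\cite{BDPST}, who separate the limit behavior of a cellular automaton from its Ces\`aro limit behavior. In their automaton, signals launched at time $0$ carry the age of the configuration. The zones that know this age merge at a controlled rate, and the machinery has vanishing density. The zones can then act together during rare and short windows, which the Ces\`aro mean does not see.

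Our setting imposes two constraints. In continuous time every signal accumulates an error, so merging must also reduce errors: we merge by taking medians. And since we want uniqueness among all measures, no part of the machinery may stand still: it is built entirely from particles that keep moving and are never created.

Section~\ref{sec:def} fixes the definitions. The proof then has three parts:
\begin{itemize}
\item Section~\ref{sec:tool} describes a planar system that has a unique stationary measure and can run any sufficiently sparse network of moving particles (Theorem~\ref{thm:tool});
\item Section~\ref{sec:net} builds sparse networks whose root arrives on time, up to a bounded error, after an arbitrarily long journey (Theorem~\ref{thm:net});
\item Section~\ref{sec:conv} sends infinitely many such networks through the origin and discusses which types of convergence survive.
\end{itemize}

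The examples of~\cite{JK14,KJ24} are stronger than ours in one respect: they are locally irreducible, while our system has an absorbing configuration. We do not settle the problem under the additional assumption of positive rates. The mechanisms are also different, since our system does not oscillate.

\section{Definitions}\label{sec:def}

\subsection{Particle Systems}

\begin{definition}[Particle system]
A \emph{particle system} on $\Z^d$ is given by a finite set of states $\Omega_0$, a finite set $N\subset\Z^d$, and rates $r(u,v)\geq0$ for $u,v\in\Omega_0^N$. On each translate of $N$, the pattern $u$ is replaced by $v$ at rate $r(u,v)$.
\end{definition}

We write $\xi_t$ for the configuration at time $t$, and $\P_\xi$ for the law of the process started from $\xi$. A probability measure is \emph{stationary} if the evolution preserves it. The system is \emph{ergodic} if there is a measure to which the law of $\xi_t$ converges weakly for every $\xi$.

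We use a standard consequence of the graphical construction, \emph{finite speed of propagation} (see~\cite{Lig85,Swa}). For every finite $\Lambda$ and all $T,\delta>0$, there is a finite box such that changing the initial configuration or the dynamics outside it changes the law of $\xi_T|_\Lambda$ by at most $\delta$ in total variation.

An event holds \emph{with overwhelming probability (w.o.p.) in $n$} if, for every $p$, it fails with probability at most $C_pn^{-p}$. Constants are uniform in the speeds, lengths and stage numbers introduced below. This notion is stable under intersections of polynomially many events.

\subsection{Paths and Followers}

A \emph{path} is a nondecreasing right-continuous map $\R\to\Z$ with unit jumps. A \emph{clock} is a pair of independent Poisson processes on $\R$: the \emph{free} rings, of rate $1/2$, and the \emph{conditional} rings, of rate $3/2$.

\begin{definition}[Target]
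Given a clock, a path $p$ \emph{obeys the target} $Y$ if it jumps exactly at the free rings and at the conditional rings $t$ with $p(t-)<Y(t-)$.
\end{definition}

Thus $p$ jumps at rate $f(Y-p)$, where $f(\eta)=2$ for $\eta\geq1$ and $f(\eta)=1/2$ for $\eta\leq0$. The rule is monotone: if $p,p'$ obey $Y\leq Y'$ with the same clock and $p(s)\leq p'(s)$, then $p\leq p'$ after time $s$.

For $z\in(1/2,2)$, let $\pi_z$ be the law on $\Z$ proportional to $(z/2)^\eta$ for $\eta\geq0$ and to $(2z)^\eta$ for $\eta\leq0$. Its mean $\rho(z)$ is smooth in $z$, and
\begin{equation}\label{eq:balance}
f(\eta)\pi_z(\eta)=z\,\pi_z(\eta-1).
\end{equation}

Let $p_0$ be a Poisson path of rate $z$, and let $p_i$ obey $p_{i-1}$ for $1\leq i\leq J$, with independent clocks. The gaps $\eta_i=p_{i-1}-p_i$ form a zero-range process with values in $\Z$, of the kind studied in~\cite{Bal03}. Let $\mathcal L$ be its generator. Let $\theta_ig$ be the function $g$ with $\eta_i$ increased by one, and let $\theta_0=\theta_{J+1}$ be the identity. By~\eqref{eq:balance}, under $\pi_z^{\otimes J}$ we have $\E[\mathcal Lg]=z\sum_{i=0}^J\E[\theta_{i+1}g-\theta_ig]=0$. So this measure is stationary, and
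\begin{equation}\label{eq:dirichlet}
-\E[g\,\mathcal Lg]=\frac z2\sum_{i=0}^J\E\bigl[(\theta_ig-\theta_{i+1}g)^2\bigr].
\end{equation}
We call the stationary version, defined for all real times, the \emph{equilibrium chain of speed $z$}. Each of its paths is $zt+o(|t|)$ as $t\to-\infty$.

For general targets we start from the remote past, as in Loynes' construction for queues~\cite{Loy62}.

\begin{definition}[Follower]
For an integer $T$, let $p^T$ obey $Y$ from time $-T$ on, with $p^T(-T)=Y(-T)$. The \emph{follower} of $Y$ is $p(t)=\limsup_{T\to\infty}p^T(t)$.
\end{definition}

The follower is monotone in $Y$ and commutes with integer translations of space and time. Its value at $t$ depends only on the target and the clock up to $t$.

\begin{lemma}\label{lem:follower}
For almost every clock, the following holds for every path $Y$. If the limit points of $Y(t)/t$ as $t\to-\infty$ lie in $[a,b]\subset(1/2,2)$, then the follower of $Y$ is a path, obeys $Y$, and has the same property.
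\end{lemma}
\begin{proof}
Take a rational $z\in(1/2,a)$ and an equilibrium chain $(p_0,p_1)$ of speed $z$ driven by the clock. Given $t_0$, translate the chain so that $p_0\geq Y$ up to time $t_0$. For large $T$ we have $p_1(-T)\geq Y(-T)$, hence $p^T\leq p_1$ up to $t_0$. Speeds in $(b,2)$ give lower bounds in the same way. So the follower is finite and has the stated slopes. The evolution between two given times is a nondecreasing map of $\Z$, so it commutes with the limsup of a bounded sequence. Hence the follower obeys $Y$.
\end{proof}

\subsection{Networks}

\begin{definition}[Network]
Let $q\geq3$ be odd. A \emph{network} is a finite rooted tree whose vertices are called \emph{particles}. The \emph{row} of a particle is its distance to the root, and its children, which lie in the row above, are its \emph{leaders}. The leaves are called \emph{sources} and all lie in the top row. Every other particle either has one leader, and is \emph{plain} or \emph{marked}, or has $q$ leaders and is a \emph{gate}.
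\end{definition}

In an \emph{evolution} of the network, the sources move along prescribed paths. Every other particle has its own clock and obeys a target. The target of a plain particle is the position of its leader. That of a marked particle is this position plus one. That of a gate is the median of the positions of its leaders.

An edge of the tree is called a \emph{tether}. It \emph{covers} the closed interval between the positions of its ends. The \emph{load} at a given time is the largest number of tethers that join the same two rows and cover a common point. It also bounds the number of particles of a row that share a position.

\section{Construction Toolbox}\label{sec:tool}

The goal of this section is the following statement, after which we can reason about networks only.

\begin{theorem}\label{thm:tool}
For all $q$ and $M$ there is a particle system on $\Z^2$, with a distinguished empty state, such that:
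\begin{enumerate}
\item its only stationary measure is the point mass $\delta_\emptyset$ on the empty configuration;
\item every position of a network with load at most $M$ is encoded by a finite configuration, where a particle of row $y$ and position $x$ is stored at $(x,y)$. If the sources are moved externally along their paths, the system reproduces the evolution of the network until the load first exceeds $M$.
\end{enumerate}
\end{theorem}

\subsection{Invisible Tethers}

A particle needs to know on which side each of its leaders is, however far away they are. We cannot draw the tethers on the lattice, because an infinite tether would then be a fixed point. We record them only at the places where something changes.

A site $(x,y)$ has $M$ \emph{slots}, each vacant or holding a particle together with its kind. It also has a \emph{table}, which is either blank or a partial matching of the following ports:
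\begin{itemize}
\item $M$ left lanes and $M$ right lanes;
\item $q$ ports for each slot of $(x,y)$, and one for each slot of $(x,y+1)$.
\end{itemize}
The empty state has vacant slots and a blank table.

To encode a network, consider the tethers between rows $y$ and $y+1$. On each bond $[x,x+1]$, give distinct lanes in $\{1,\dots,M\}$ to the tethers covering it. If none of these tethers ends at $x$, we require each to have the same lane on both sides of $x$, and the table at $(x,y)$ is blank. Otherwise the table records how the lanes in use and the tether ends at $x$ are connected. A particle can then read from its own table whether each leader is to its left, to its right, or at the same position.

\subsection{The Rules}

There are two transitions, defined on all configurations.

\paragraph{Jumps.} A particle at $(x,y)$ jumps at rate $2$ if its table says that it is strictly behind its target, and at rate $1/2$ in every other case. For a gate, being behind means that a majority of its leaders are strictly to its right.

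The particle moves to the first vacant slot of $(x+1,y)$. For each $y'\in\{y-1,y\}$ such that it has a tether between rows $y'$ and $y'+1$, the tables at $(x,y')$ and $(x+1,y')$ are updated as follows. The old tables tell how all tethers meeting $[x,x+1]$ run there. (If the table at $x+1$ is blank, the lanes in use are read at $x$.) We keep the lanes on all other bonds and choose new ones on $[x,x+1]$:
\begin{itemize}
\item if no tether ends at $x$ any more, the tethers over $[x,x+1]$ are those over $[x-1,x]$; they keep their lanes, and the table at $x$ becomes blank;
\item otherwise, distinct lanes are assigned in some fixed order, and the table at $x$ is rewritten accordingly.
\end{itemize}
A tether now ends at $x+1$, so the table there is allowed to record whatever connections result.

If there is no vacant slot, if more than $M$ lanes are needed, or if the tables involved are inconsistent, the jumping particle is \emph{deleted} instead and nothing else changes.

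\paragraph{Cleaning.} If neither $(x,y)$ nor $(x,y+1)$ holds a particle, the table at $(x,y)$ becomes blank at rate $1$.

\begin{remark}\label{rem:finite}
Each transition reads and writes only within distance $2$ of a non-empty site. Hence two configurations evolve independently as long as their supports stay at distance at least $5$. A configuration supported in $[-R,R]^2$ stays supported in $[-R,\infty)\times[-R-1,R]$, and almost surely leaves every finite box forever.
\end{remark}

\subsection{Proof of the Theorem}

As long as the load stays at most $M$, jumps turn encodings into encodings at the right rates, and cleaning has no effect. This gives the second item.

For the first item, note that $\delta_\emptyset$ is stationary. Take any stationary measure and fix a row. Let $m_x$ be the mean number of particles at $x$. Let $a_x$ be the mean rate of arrivals at $x$, and $d_x$ the mean rate at which particles of $x$ are deleted. Stationarity gives
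\[a_x=a_{x+1}+d_x,\qquad m_x/2\leq a_x\leq 2m_x\leq 2M.\]
So $a_x$ is nonincreasing in $x$, and $\sum_xd_x\leq2M$.

Suppose that $m_{x_0}>0$. Then $m_x\geq m_{x_0}/4$ for all $x\leq x_0$. Choose an integer $h\geq4(M+1)/m_{x_0}$. Every interval $I$ of $h$ sites to the left of $x_0$ holds at least $M+1$ particles on average. It therefore holds at least $M+1$ particles with probability at least $1/(Mh)$.

In that case select $M+1$ of them and let them walk in turn to the right end of $I$, with no other jump into or out of a site of $I$. They do not fit in one site, so one of them is deleted. This requires at most $(M+1)h$ prescribed jumps, each of rate at least $1/2$, while the excluded jumps have total rate at most $2M(h+1)$. So a deletion occurs in $I$ within unit time with probability bounded below in terms of $M$ and $h$.

Hence $\sum_{x\in I}d_x$ is bounded below uniformly in $I$, which contradicts summability. Thus there are almost surely no particles. The cleaning rule then forces all tables to be blank.\qed

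\section{Building Punctual Networks}\label{sec:net}

In this section the appointment is at time $0$, and the network comes from time $-\infty$.

\begin{theorem}\label{thm:net}
There are $q$, $M$ and constants $(R_y)_{y\geq0}$ with the following property. There are networks of arbitrarily large height, whose marks and source paths are random and independent of the clocks, with evolutions defined for all real times and not anticipating the clocks, such that with probability at least $0.9$:
\begin{enumerate}
\item the load is at most $M$ at all times $t\leq0$;
\item each row $y$ has at most $R_y$ particles, and they lie in $[-R_y,R_y]$ at time $0$.
\end{enumerate}
\end{theorem}

\subsection{Overview}

The network alternates long chains of followers, called wires, and trees of gates. It rests on three facts.
\begin{itemize}
\item A wire of length $\ell$ transmits a straight path with an error below $\ell^{0.38}$ (Section~\ref{sub:wires}). It is essential that this exponent is smaller than $1/2$.
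\item A tree of gates with $Q$ independent inputs divides the error by almost $\sqrt Q$ (Sections~\ref{sub:gates} and~\ref{sub:stars}). So about $\ell^{0.79}$ wires of length $\ell$ suffice to reach a bounded error.
\item So few wires can be spread thinly over a width of order $\ell$ (Section~\ref{sub:room}). They would still pile up if they traveled together for too long. We therefore give them slightly different speeds, so that they come together only near time $0$.
\end{itemize}
No exponent is optimized.

\subsection{Wires}\label{sub:wires}

In equilibrium, fluctuations travel along the chain at the speed $\gamma=z/\chi$, where $\chi$ is the variance of $\pi_z$. The next lemma quantifies this. Its proof is a one-block estimate of a type familiar from~\cite{GJ14,JM18}.

\begin{lemma}\label{lem:equilibrium}
Consider the equilibrium chain of speed $z\in[0.8,1.2]$, and put $h_i(t)=p_i(t)-zt+i\rho(z)$. Let $1\leq j\leq n$ and $\tau=j/\gamma$. Then, w.o.p.\ in $n$,
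\[|h_j(\tau)-h_0(0)|\leq n^{0.377}.\]
\end{lemma}
\begin{proof}
Write $\rho=\rho(z)$, $B=n^{3/4}$ and $m=\lceil n^{1/2}\rceil$. Extend the chain so that it contains all indices used below. Fix a smooth function $\Psi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $i\geq1$ and $0\leq t\leq\tau$, put
\[\Psi_i(t)=\Psi\Bigl(\frac{i-1-\gamma t}{B}\Bigr),\qquad\phi_i=\Psi_i-\Psi_{i+1},\]
\[H=\sum_i\phi_ih_i=h_0-\sum_i\Psi_i\,(\eta_i-\rho).\]
At each time, $O(B)$ of the weights $\phi_i$ are nonzero, and they are $O(1/B)$. Both $H(0)-h_0(0)$ and $H(\tau)-h_j(\tau)$ are sums of $O(B)$ independent centered terms with exponential tails. So all their $L^p$ norms are $O(n^{3/8})$.

We have $\dot\Psi_i=\gamma\phi_i+O(B^{-2})$, and therefore
\[H(\tau)-H(0)=\int_0^\tau\sum_i\phi_iV(\eta_i)\,dt+E_1+E_2,\qquad V(\eta)=f(\eta)-z-\gamma(\eta-\rho).\]
Here $E_1$ comes from the $O(B^{-2})$ terms and has $L^p$ norms $O(nB^{-3/2})=O(1)$. The term $E_2$ is a martingale with jumps $O(1/B)$ and predictable variation $O(n/B)$, so $|E_2|\leq n^{3/8}$ w.o.p. It remains to bound the integral.

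\emph{Decomposition.} Define $u$ by $\pi_z(\eta)u(\eta)=\sum_{\eta'>\eta}\pi_z(\eta')V(\eta')$. Since $V$ is centered and $\pi_z$ has geometric tails, $|u(\eta)|\leq C(1+|\eta|)$. Summation by parts and~\eqref{eq:balance} give
\[\E u=\E[\eta V(\eta)]=z-\gamma\chi=0.\]
Put $u_i=u(\eta_i)$ and $X_i=f(\eta_i)/z$. By~\eqref{eq:balance}, the adjoint $\theta_i^*$ decreases $\eta_i$ by one in the argument and then multiplies by $X_i$. Hence $V(\eta_i)=\theta_i^*u_i-u_i$, and for $l>i$,
\[V(\eta_i)=\sum_{b=i}^{l-1}(\theta_b^*-\theta_{b+1}^*)u_i+u_i(X_l-1).\]
Averaging over $l=i+1,\dots,i+m$, we obtain
\[\sum_i\phi_iV(\eta_i)=\sum_b(\theta_b^*-\theta_{b+1}^*)w_b+G,\]
where
\[w_b=\sum_{b-m<i\leq b}\Bigl(1-\frac{b-i}m\Bigr)\phi_iu_i,\qquad G=\sum_i\frac{\phi_iu_i}{m}\sum_{l=i+1}^{i+m}(X_l-1).\]
Read in decreasing order of $i$, the terms of $G$ are martingale differences. Burkholder's inequality gives $\|G\|_p\leq C_p(Bm)^{-1/2}$. So $\int_0^\tau G\,dt$ has $L^p$ norms $O(n^{3/8})$.

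\emph{The gradient terms.} At each time $O(B)$ of the $w_b$ are nonzero, and $\|w_b\|_p\leq C_p\sqrt m/B=O(n^{-1/2})$. Let $\tilde w_b$ be $w_b$ clipped to $[-n^{-0.499},n^{-0.499}]$. Then $\|w_b-\tilde w_b\|_1$ decays faster than any power of $n$, and $\theta_b^*$ preserves $L^1$ norms. So w.o.p.\ the integral changes by at most $1$ if we replace the gradient terms by
\[F_t=\sum_b(\theta_b^*-\theta_{b+1}^*)\tilde w_b.\]
For a stationary chain, the Feynman--Kac formula gives
\[\log\E\exp\Bigl(\lambda\int_0^\tau F_t\,dt\Bigr)\leq\int_0^\tau\sup_{\E g^2=1}\bigl\{\lambda\E[F_tg^2]+\E[g\,\mathcal Lg]\bigr\}\,dt.\]
(See~\cite[Appendix~1]{KL99}. One differentiates the $L^2$ norm of the solution of the backward equation, so reversibility is not needed.) Now
\[\E[F_tg^2]=\sum_b\E\bigl[\tilde w_b(\theta_bg-\theta_{b+1}g)(\theta_bg+\theta_{b+1}g)\bigr],\]
and $\E(\theta_bg)^2=\E[X_bg^2]\leq2/z$. By Young's inequality and~\eqref{eq:dirichlet}, the supremum is at most
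\[C\lambda^2\sum_b\|\tilde w_b\|_\infty^2\leq C\lambda^2n^{-0.248}.\]
So $\int_0^\tau F_t\,dt$ is sub-Gaussian at scale $n^{0.376}$, and the lemma follows.
\end{proof}

We pass to a straight input by comparison with equilibrium chains of nearby speeds, in the spirit of~\cite{BCS06}. A Poisson path stays on one side of a line with a probability that is only polynomially small, so we can afford to condition on this event.

\begin{lemma}\label{lem:line}
Let $z\in[0.9,1.1]$ and $p_0(t)=\lfloor zt\rfloor$, and let $p_i$ be the follower of $p_{i-1}$. For $1\leq j\leq n$, w.o.p.\ in $n$,
\[|p_j(0)+j\rho(z)|\leq n^{0.378}.\]
\end{lemma}
\begin{proof}
Let $(p'_i)$ be an equilibrium chain of speed $z'=z-1/n$ driven by the same clocks, and let $\tau=j/\gamma(z')=O(n)$. Normalize it by $p'_0(-\tau)=\lfloor-z\tau\rfloor+C_0$, where $C_0$ is a large integer constant. Let $\mathcal E$ be the event that $p'_0$ makes
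\begin{itemize}
\item at most $zs+1$ jumps in $(-\tau-s,-\tau]$, for all $s\geq0$, and
\item at least $z's-1$ jumps in $(-\tau,-\tau+s]$, for all $0\leq s\leq\tau$.
\end{itemize}
These two conditions are independent. By the classical ruin estimates for the Poisson process, their probabilities are at least $c/n$ and $c/\sqrt n$.

On $\mathcal E$ we have $p_0\leq p'_0$ up to time $0$. By Lemma~\ref{lem:follower} and since $z'<z$, we have $p_{i-1}(-T)\leq p'_i(-T)$ for large $T$. By induction, $p_i\leq p'_i$ up to time $0$ for all $i$.

Both $p'_0(-\tau)+z'\tau$ and $j\rho(z')-j\rho(z)$ are bounded. So if $\mathcal E$ holds and $p_j(0)+j\rho(z)>n^{0.378}$, then for large $n$ the chain $(p'_i)$ violates the estimate of Lemma~\ref{lem:equilibrium} on $[-\tau,0]$. The variable $p_j(0)$ depends only on the clocks, so it is independent of $\mathcal E$. Dividing by $\P(\mathcal E)\geq cn^{-3/2}$ gives the upper bound.

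For the lower bound take $z'=z+1/n$ and replace $C_0$ by $-C_0$. Require at least $zs-1$ jumps in the first condition, and at most $z's+1$ in the second. The same estimates apply.
\end{proof}

\begin{definition}
A function $Y$ is \emph{$(z,a,\epsilon)$-straight} if $|Y(t)-zt|\leq a+\epsilon|t|$ for all $t\leq0$.
\end{definition}

\begin{corollary}\label{cor:wire}
Let $z\in[1,1.01]$ and $0\leq\epsilon\leq1/n$. W.o.p.\ in $n$, the clocks of a chain of at most $n$ followers have the following property. Whenever the input $p_0$ is $(z,a,\epsilon)$-straight, every $p_i+i\rho(z)$ is $(z,\,a+n^{0.379},\,\epsilon+n^{-5000})$-straight.
\end{corollary}
\begin{proof}
For $t\leq0$ the input lies between two lines of slopes $z\pm\epsilon$. By monotonicity it suffices to control the followers of these lines, and $i\rho(z\pm\epsilon)=i\rho(z)+O(1)$. Apply Lemma~\ref{lem:line} with the origin of time moved to each integer $t\leq0$. Use the parameter $n$ if $|t|\leq n^{10000}$. Otherwise use the parameter $|t|$, and note that $|t|^{0.378}\leq n^{-5000}|t|$. Sum the failure probabilities over $i$ and $t$. Non-integer times cost an additive constant, since paths are nondecreasing.
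\end{proof}

\subsection{Gates}\label{sub:gates}

The first lemma is the classical amplification by iterated majorities~\cite{vN56,Val84}. It fixes $q$ for the rest of the paper.

\begin{lemma}\label{lem:majority}
There is an odd $q$ with the following property. Put independent bits on the $Q=q^J$ leaves of a complete $q$-ary tree, each equal to $1$ with probability at most $\frac12-\frac14Q^{-0.49}$. Then their iterated majority is $0$, w.o.p.\ in $Q$.
\end{lemma}
\begin{proof}
One level replaces an upper bound $p$ by $g(p)=\P(\mathrm{Bin}(q,p)>q/2)$. We have $g'(p)=g'(\frac12)(4p(1-p))^{(q-1)/2}$ and $g'(\frac12)\sim\sqrt{2q/\pi}$. So for large $q$,
\[g(\tfrac12-\delta)\leq\tfrac12-q^{0.495}\delta\qquad(0\leq\delta\leq1/q).\]
Also $g(p)<p$ on $(0,\frac12)$. For large $J$, the bound is thus at most $\frac12-\frac1q$ after $\lceil0.995J\rceil$ levels, and at most $1/16$ after a bounded number of further levels. From there on, $g(p)\leq2^qp^{q/2}\leq p^2$. The final bound is at most $\exp(-Q^c)$ for some $c>0$.
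\end{proof}

The second lemma says that a particle stays much closer to its target than the target does to a line. Given a scale $\ell$, put
\begin{equation}\label{eq:scale}
W=\lceil\ell^{0.38}\rceil,\qquad\epsilon=\ell^{-4000},\qquad A(t)=W+\epsilon|t|.
\end{equation}
Call a path $Y$ \emph{steady} if
\[|Y(t)-Y(s)-(t-s)|\leq10A(s)+(t-s)/10\qquad\text{for all }s\leq t\leq0.\]

\begin{lemma}\label{lem:lag}
Consider a network whose sources move along translates of $\lfloor zt\rfloor$, with speeds $z\in[1,1.01]$, and whose other particles are the followers of their targets. Let $p$ be one of the latter, with target $Y$. W.o.p.\ in $\ell$, if $Y$ is steady then $|Y(t)-p(t)|\leq A(t)^{0.51}$ for all $t\leq0$.
\end{lemma}
\begin{proof}
Consider the Poisson processes of $p$ and of its leaders. W.o.p., for all $s\leq t\leq0$, each of their counts in $(s,t]$ is within $(A(t)+t-s)^{0.505}$ of its mean. This follows from Chernoff's bound, summed over integers $s$ and $t$.

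Suppose $Y(t)>p(t)$, and let $s$ be the beginning of the current period during which $Y>p$. In this period $p$ jumps at every ring, so $s$ is finite by Lemma~\ref{lem:follower}. We get
\[0<Y(t)-p(t)\leq1+Y(t)-Y(s)-2(t-s)+2(A(t)+t-s)^{0.505}.\]
Since $Y$ is steady and $A(s)=A(t)+\epsilon(t-s)$, this forces $t-s\leq CA(t)$.

The increment of a median lies between the smallest and the largest increment of its arguments. No leader has rate above $2$, so $Y(t)-Y(s)\leq2(t-s)+CA(t)^{0.505}$. Inserting this in the display gives the bound. The case $Y(t)<p(t)$ is symmetric: $p$ then jumps only at its free rings, and no leader has rate below $1/2$.
\end{proof}

\subsection{Merging}\label{sub:stars}

\paragraph{Scales.} Fix a large $\ell_0$ and define $\ell_k$ by $\ell_{k-1}=\ell_k^{0.999}$. Let $W_k$ and $\epsilon_k$ be given by~\eqref{eq:scale} with $\ell=\ell_k$. Let $Q_k$ be the least power of $q$ that is at least $\ell_k^{0.00079}$, and put $n_k=Q_1\cdots Q_k$. All inequalities below hold for every $k\geq1$ once $\ell_0$ is large enough. In particular, since $0.49\cdot0.79>0.38$,
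\begin{equation}\label{eq:param}
n_k\leq\ell_k^{0.791},\qquad W_kQ_k^{-0.49}\leq W_{k-1}/20.
\end{equation}

\paragraph{The tree.} A \emph{star} of stage $k$ consists of a \emph{selector} and $Q_k$ \emph{wires}. The selector is a complete $q$-ary tree of gates with $Q_k$ inputs, and a wire leads to each input. The lowest gate is the \emph{output} of the star.

Fix $K$. The network has one star of stage $1$, whose output is the root. For $k<K$, each wire of stage $k$ is fed by the output of its own star of stage $k+1$. The wires of stage $K$ are fed by sources. There are $n_k$ wires of stage $k$.

\paragraph{Rows.} Put $y_1=0$ and $y_{k+1}=y_k+\lceil2\ell_k\rceil$. Cut $[y_k,y_k+n_k)$ into blocks of $Q_k$ rows, one for each star of stage $k$. Place the gates of the star in distinct rows of its block, each above the gate it feeds, with the output in the lowest row. Place the sources in row $y_{K+1}$. Every connection, in a wire or in a selector, is a chain with one plain particle in each intermediate row. Then:
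\begin{itemize}
\item each row contains at most one gate and meets at most two stages;
\item a wire $e$ of stage $k$ has $j_e\in[\ell_k,3\ell_k]$ particles;
\item a branch of a selector of stage $k$ has at most $Q_k$ particles.
\end{itemize}

\paragraph{Speeds.} The star of stage $1$ has speed $1$. The wires of a star of stage $k$ and speed $z$ have the speeds $z+i\ell_k^2\epsilon_k$, for $1\leq i\leq Q_k$. A star or a source has the speed $z_e$ of the wire $e$ that it feeds.

All speeds lie in $[1,1.01]$. The speeds of two wires of stage $k$ differ by at least $\ell_k^2\epsilon_k$. Every source above a wire of stage $k$ has a speed within $\epsilon_k$ of that of the wire.

\paragraph{Paths.} A source of speed $z$ moves along an integer translate of $\lfloor zt\rfloor$. Every other particle is the follower of its target, which is well defined by Lemma~\ref{lem:follower}. Translating all sources above a wire translates the wire and everything above it. We choose these translations from stage $K$ downwards.

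Let $e$ be a wire of stage $k$, and suppose that the higher stages have been treated. Let $p_0$ be its input and $p_1,\dots,p_{j_e}$ its paths at this point. Put $Y_e=p_{j_e}+\lfloor j_e\rho(z_e)\rfloor$. Let $\tilde Y_e(t)$ be $Y_e(t)-z_et$ clipped to $[-W_k/4,W_k/4]$, and let $b_e=\lfloor\E\tilde Y_e(0)\rfloor$. Take a new independent variable $U_e$, uniform in $\{-W_k,\dots,W_k\}$. Translate the sources above $e$ so that the last particle of $e$ has the path
\[Z_e=Y_e-b_e+U_e.\]
This translation is $O(\ell_k)$. The variable $U_e$ makes the law of $Z_e(t)$ flat near its center, so that the mean determines the median.

The paths of a star once its own wires have been translated, but before any translation of a lower stage, are called its \emph{local paths}.

\begin{definition}
A star of stage $k$ and speed $z$ is \emph{good} if, with the notation~\eqref{eq:scale} for $\ell=\ell_k$:
\begin{enumerate}
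\item[(a)] in each of its wires $e$, before translation, every $p_i+i\rho(z_e)$ with $0\leq i\leq j_e$ is $(z_e,W/9,\epsilon)$-straight;
\item[(b)] each of its particles is within $A(t)^{0.51}$ of its target at all times $t\leq0$;
\item[(c)] the local path of its output is $(z,W_{k-1}/10,\epsilon_{k-1}/2)$-straight.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
With probability at least $1-\ell_k^{-3}$, a given star of stage $k$ and all stars above it are good.
\end{lemma}
\begin{proof}
We use downward induction on $k$ and drop the index $k$. The stars above are all good outside an event of probability at most $Q\ell_{k+1}^{-3}\leq\ell^{-3}/2$. In that case the input of each wire $e$ is $(z_e,W/10,\epsilon/2)$-straight. This is also true for $k=K$. It suffices to show that (a), (b) and (c) then hold on an event of overwhelming probability in $\ell$.

\emph{Properties (a) and (b).} Corollary~\ref{cor:wire} with $n=\lceil3\ell\rceil$ gives (a). Hence $Y_e$ is $(z_e,W/8,\epsilon)$-straight and $Z_e$ is $(z_e,2W,\epsilon)$-straight. All targets in the wires are steady, so Lemma~\ref{lem:lag} gives (b) there.

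Each $Z_e$ satisfies the steadiness inequality with $4A(s)$ in place of $10A(s)$, and so does every iterated median of the $Z_e$. Now go down the selector. If (b) holds above a particle, its target is within $QA^{0.51}\leq A$ of the corresponding iterated median. So this target is steady, and Lemma~\ref{lem:lag} applies again. This proves (b). It also shows that the output $p$ and the iterated median $Z$ of all the $Z_e$ satisfy
\begin{equation}\label{eq:median}
|p(t)-Z(t)|\leq QA(t)^{0.51}\qquad(t\leq0).
\end{equation}

\emph{The means are almost constant in time.} Let $t$ be an integer. Shifting time by $t$ preserves the law of the clocks. It moves the path of every source above $e$ by $z_et$, up to an error of at most $\epsilon|t|+1$. Followers and medians are monotone and commute with translations. So $Y_e(t)-z_et$ is within $\epsilon|t|+2$ of a variable distributed as $Y_e(0)$, and
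\[|\E\tilde Y_e(t)-\E\tilde Y_e(0)|\leq\epsilon|t|+2.\]

\emph{Property (c) at late times.} Let $T=\lceil\ell^{3997}\rceil$, and let $t\in[-T,0]$ be an integer. Then $\epsilon|t|\leq1$ and $|(z_e-z)t|\leq1$. By (a), the clipping has no effect outside an event of probability at most $1/\ell$. When it has no effect,
\[Z_e(t)-zt=\Gamma+U_e,\qquad\text{where }\Gamma=\tilde Y_e(t)-b_e+(z_e-z)t.\]
The variable $\Gamma$ is independent of $U_e$, with $|\Gamma|\leq W/2+2$ and $|\E\Gamma|\leq5$. Put $x=WQ^{-0.49}$. Since $|x-\Gamma|\leq W$, conditioning on $\Gamma$ gives
\[\P(\Gamma+U_e>x)=\frac12-\frac{x-\E\Gamma+O(1)}{2W+1}.\]
Therefore $\P(Z_e(t)-zt>x)\leq\frac12-\frac14Q^{-0.49}$, and likewise for deviations below $-x$.

The $Z_e$ are independent, since they depend on disjoint subtrees. By Lemma~\ref{lem:majority}, w.o.p.\ $|Z(t)-zt|\leq x$ for all integers $t\in[-T,0]$. As $Z$ is nondecreasing, $|Z(t)-zt|\leq x+2$ on the whole interval. With~\eqref{eq:param} and~\eqref{eq:median}, this gives $|p(t)-zt|\leq W_{k-1}/10$ there.

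\emph{Property (c) at early times.} For $t<-T$, we only use that $Z(t)$ is one of the $Z_e(t)$:
\[|p(t)-zt|\leq Q\ell^2\epsilon|t|+3A(t)\leq\tfrac12\ell^{-3996}|t|=\tfrac12\epsilon_{k-1}|t|.\qedhere\]
\end{proof}

\subsection{Making Room}\label{sub:room}

So far no particle is marked, and the stars may lie on top of each other. We spread them out by slanting the wires.

For each wire $e$ of stage $k$, take a new independent variable $D_e$, uniform in $\{1,\dots,\lfloor\ell_k\rfloor\}$, and mark the $D_e$ highest particles of $e$. From the path of each particle, sources included, subtract the number of marked particles strictly below it on its branch to the root. The new paths form an evolution of the marked network, and from now on positions refer to them.

The position of a particle in a star $S$ of stage $k$ is thus the sum of three terms:
\begin{itemize}
\item its local path, which does not involve any $D_e$;
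\item minus the number of marks below it in its own wire (zero in the selector);
\item a translation $\Theta_S=O(\ell_{k-1})$, common to the whole star, which involves only variables $U_e$ and $D_e$ of lower stages.
\end{itemize}
If $S$ feeds the wire $e$, then $\Theta_S+D_e$ involves no variable $D$ of stage $k-1$.

\begin{lemma}\label{lem:load}
Let $k\leq K$. Outside an event of probability at most $1/\ell_k$, the following holds if all stars are good. At any time $t\leq0$ and in any row, at most $10^{12}$ particles of stage $k$, gates excepted, are joined to their leader by a tether covering a given point.
\end{lemma}
\begin{proof}
Drop the index $k$ and suppose that all stars are good. The tethers in question have length at most $A(t)^{0.51}+1$.

At a given time, associate a wire of stage $k$ to each particle of stage $k$. For a particle of a wire, take that wire. A particle of a selector is within $QA(t)^{0.51}$ of the last particle of some wire above it in its star, by (b); take such a wire. Distinct particles of one row receive distinct wires, because their subtrees are disjoint.

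\emph{Early times.} Let $|t|\geq1/\epsilon$. By (a), a particle associated to $e$ lies, together with its tether, within $O(\ell+\epsilon|t|)$ of $z_et$. The points $z_et$ are at least $\ell^2\epsilon|t|$ apart. So the tethers of a row are disjoint.

\emph{Late times.} Put $L=\ell^{0.195}$. For $|t|\leq1/\epsilon+1$ we have $QA(t)^{0.51}+1\leq L$. Fix a row $y$, an integer time $t\leq0$ in this range, and an integer $x$ with $|x|\leq\ell^{4001}$. On the good event no other $x$ can be covered. The next two estimates are made without conditioning on goodness.

First, for $k\geq2$, condition on everything except the variables $D_e$ of stage $k-1$. The stars of stage $k$ are then translated independently and uniformly. Each has at most $Q$ particles in row $y$. The events that a star has such a particle within $3L$ of $x$ are independent, and the sum of their probabilities is at most
\[n_k\frac{6L+1}{\lfloor\ell_{k-1}\rfloor}\leq8\,\ell^{0.791+0.195-0.999}\leq\ell^{-0.01}.\]
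For $k=1$ there is only one star.

Second, fix a star and condition on everything except the variables $U_e$ of its wires. These wires are then translated independently and uniformly. Consider the events that a wire has its particle of row $y$, or its last particle, within $3L$ of $x$. They are independent, and the sum of their probabilities is at most
\[2Q\,\frac{6L+1}{2W+1}\leq\ell^{-0.01}.\]

In each case, the probability that at least $10^6$ of the events occur is at most $\ell^{-10000}$. There are at most $\ell^{8004}$ choices of $y$, $t$, $x$ and the star. Also, w.o.p., no particle of stage $k$ makes more than $L$ jumps in a unit time interval of our range. We discard all these exceptional events.

Now suppose that the tether of a particle covers $x$ at a real time $t\in[-1/\epsilon,0]$. At time $\lfloor t\rfloor$ the particle is within $2L$ of $x$. So its star is counted in the first estimate, and its associated wire in the second. There are at most $10^6\cdot10^6$ such particles.
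\end{proof}

\subsection{Proof of the Theorem}

Take $M=2\cdot10^{12}+q$, and take $\ell_0$ so large that $\ell_1^{-3}+\sum_{k\geq1}1/\ell_k\leq0.1$. By Lemmas~\ref{lem:good} and~\ref{lem:load}, with probability at least $0.9$ all stars are good and the conclusion of Lemma~\ref{lem:load} holds for every $k$.

A row meets at most two stages and contains at most one gate, so the load is then at most $M$. By (a) and (b), every particle of stage $k$ is within $C\ell_k$ of the origin at time $0$, and the sources are within $C\ell_K$. A row below $y_{k+1}$ has at most $n_k$ particles. None of these constants depends on $K$, which is arbitrary.\qed

\section{Types of Convergence}\label{sec:conv}

\subsection{Failure of Ergodicity}

\begin{theorem}\label{thm:main}
For every $d\geq2$ there is a particle system on $\Z^d$, with finitely many states and translation-invariant rates of finite range, that has a unique stationary measure and is not ergodic. More precisely, its only stationary measure is $\delta_\emptyset$, and there are a configuration $\xi$ and a finite set $\Lambda$ such that
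\[\limsup_{t\to\infty}\ \P_\xi(\xi_t\text{ has a particle in }\Lambda)\geq\frac12.\]
\end{theorem}
\begin{proof}
It suffices to treat $d=2$. In higher dimension, run independent copies on parallel planes; the marginal of a stationary measure on each plane is stationary, hence equal to $\delta_\emptyset$.

Take $q$, $M$ and $(R_y)$ from Theorem~\ref{thm:net}, and the corresponding system from Theorem~\ref{thm:tool}. Let $\Lambda=[-R_0,R_0]\times\{0\}$, and write $\varphi_t(\xi)$ for the probability in the statement.

\medskip\noindent\textbf{Claim.} \emph{If $\zeta$ is supported in $[-R,R]^2$, there are a time $T\geq R$ and a finite configuration $\zeta'$, equal to $\zeta$ on $[-R,R]^2$, such that $\varphi_T(\zeta')>1/2$.}
\medskip

Let $R'=\max_{y\leq R+10}R_y$. Run a network of Theorem~\ref{thm:net} during $[-T,0]$, and independently run the system from $\zeta$ during the same interval. Call a particle of the network \emph{low} if its row is at most $R+10$. The number of low particles is bounded independently of the height. So for large $T$, whatever the height, the following three events hold together with probability at least $0.8$:
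\begin{itemize}
\item the conclusions of Theorem~\ref{thm:net} hold;
\item each low particle has more than $R+R'+10$ free rings in $[-T/2,0]$;
\item from time $-T/2$ on, all that remains of $\zeta$ lies to the right of $R'+10$ (Remark~\ref{rem:finite}).
\end{itemize}
On these events, the low particles are to the left of $-R-10$ until time $-T/2$, and they do not pass $R'$ before time $0$. So the two evolutions never interact.

Let $\zeta'$ be the union of $\zeta$ and an encoding of the network at time $-T$. Fix a realization of the marks, the source paths and the network at time $-T$ for which the three events have conditional probability at least $0.8$. For this realization $\zeta'$ is well defined and equals $\zeta$ on $[-R,R]^2$. The rings after $-T$ are independent of what we have fixed. So the system started from $\zeta'$, with externally driven sources, has the root in $\Lambda$ after time $T$ with probability at least $0.8$.

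The driving affects only the highest rows, and we may choose the height after $T$. By finite speed of propagation, removing the driving changes this probability by less than $0.1$. This proves the claim.

Starting from the empty configuration, apply the claim repeatedly to get finite configurations $\zeta_i$ and times $T_i\to\infty$ with $\varphi_{T_i}(\zeta_i)>1/2$. At the next step choose $R$ larger than before, and so large that $\varphi_{T_i}>1/2$ on all configurations equal to $\zeta_i$ on $[-R,R]^2$. This is possible by finite speed of propagation. The $\zeta_i$ converge to a configuration $\xi$ with $\varphi_{T_i}(\xi)>1/2$ for all $i$.
\end{proof}

\subsection{Convergence That Survives}

The failure of ergodicity cannot be detected from time averages, from translation-invariant initial measures, or from periodic orbits.

\begin{corollary}
In the system of Theorem~\ref{thm:main}:
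\begin{enumerate}
\item from every initial measure, the law of $\xi_t$ tends to $\delta_\emptyset$ in Ces\`aro mean;
\item from every translation-invariant initial measure, it tends to $\delta_\emptyset$;
\item every time-periodic family of laws is constant.
\end{enumerate}
\end{corollary}
\begin{proof}
Limit points of Ces\`aro means are stationary, which gives the first item. From a translation-invariant measure, the density of particles is nonincreasing. By the first item it tends to $0$, and the cleaning rule then removes the tables. Finally, the average of a periodic family over one period is stationary. It is thus the point mass $\delta_\emptyset$, which forces every member of the family to be $\delta_\emptyset$.
\end{proof}

\section{Recap of Results}

The table shows when uniqueness of the stationary measure implies ergodicity, for continuous-time systems with finitely many states.

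\begin{center}
\small
\begin{tabular}{c|c|c|c}
\bfseries Dimension & \bfseries Range & \bfseries Unique among & \bfseries Ergodicity follows?\\
\toprule
$d=1$ & finite & all measures & yes \cite{Mou95,RV96}\\
\midrule
$d\geq3$ & infinite & translation-invariant measures & no \cite{JK14}\\
\midrule
$d=1,2$ & infinite & translation-invariant measures & no \cite{KJ24}\\
\midrule
$d\geq2$ & finite & all measures & no (Thm.~\ref{thm:main})\\
\bottomrule
\end{tabular}
\end{center}

Two restricted forms of the problem are not covered. Our transitions change up to four sites at once and use many states, and we do not know whether a two-state spin-flip system can behave in the same way. Our proof of uniqueness uses that particles are never created, so a finite-range example with positive rates would need a different argument.

\end{document}
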